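# Products of Lindelöf spaces: the optimal ZFC lower bound and two questions of Usuba

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct in ZFC a regular Lindelöf space whose square has a clopen discrete subset of size $2^{\mathfrak c}$. Starting from two supercompact cardinals, we show that this is optimal: consistently, every product of three Lindelöf spaces has Lindelöf degree at most $2^{\mathfrak c}=2^{\aleph_1}$. For four factors this bound fails in ZFC. It follows that Usuba's characterizations of the least $\omega_1$-strongly compact and the least measurable cardinal by squares of Lindelöf spaces are independent of ZFC.

## 1. Introduction

Write $L$, $wL$ and $e$ for the Lindelöf degree, weak Lindelöf degree and extent, and let $\mathfrak c=2^{\aleph_0}$. Both $wL$ and $e$ are at most $L$.

### Previous results

Bagaria and Magidor [BM] proved that the least $\omega_1$-strongly compact cardinal is the supremum of the Lindelöf degrees of arbitrary products of Lindelöf spaces. Usuba [U1] proved that it is also the supremum of $L(K_\delta)$ and of $wL(K_\delta)$ over compact Hausdorff $K$, where $K_\delta$ carries the $G_\delta$-topology. The supremum of $e(K_\delta)$ is the least measurable cardinal.

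For squares, Usuba proved the following statements *after adding a Cohen real*. Here $X$ ranges over regular $T_1$ Lindelöf spaces.

* **(U1)** $\sup L(X^2)=\sup wL(X^2)$ is the least $\omega_1$-strongly compact cardinal.
* **(U2)** $\sup e(X^2)$ is the least measurable cardinal.

If the large cardinal does not exist, the statement means that the values are unbounded. The two open questions of [U1, §§3–4] ask whether (U1) and (U2) hold in ZFC. A refinement of the Cohen-model result appears in [U3].

To my knowledge, the best ZFC lower bound was $\mathfrak c$, given by the Sorgenfrey line. Whether ZFC gives two Lindelöf spaces with $L(X\times Y)>\mathfrak c$ is recorded as open in [U2, Question 1.1]. The other known examples are consistency results:

* Shelah [Sh] (see also [HJ]) obtained extent $\mathfrak c^+$.
* Gorelic [Go] obtained extent $2^{\aleph_1}$, and conjectured that this is always an upper bound. The conjecture fails in Usuba's Cohen model.
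* Usuba [U2] obtained extent greater than $\mathfrak c$ from CH together with either a Kurepa tree or $\square(\omega_2)$.

I know of no earlier consistent upper bound below the least measurable cardinal.

### New results

**Theorem A (ZFC).** Each of the following holds for some zero-dimensional Hausdorff Lindelöf space $X$.

1. $X^2$ has a clopen discrete subset of size $2^{\mathfrak c}$. Hence $e(X^2)$, $wL(X^2)$ and $L(X^2)$ are all at least $2^{\mathfrak c}$.
2. Given $n\ge1$, $X^{2^n}$ has a clopen discrete subset of size $\beth_{n+1}$.
3. Given an infinite cardinal $\mu$ with no strongly inaccessible cardinal $\le\mu$, $X^\omega$ has a closed discrete subset of size $\mu$.

**Theorem B.** Let $\lambda<\kappa$ be supercompact. In some set-forcing extension, CH holds, $2^{\aleph_1}=\lambda$, and
$$L(X_0\times X_1\times X_2)\le 2^{\aleph_1}$$
for all Lindelöf spaces $X_0,X_1,X_2$. No separation axiom is assumed.

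**Corollary.** Assume that the existence of two supercompact cardinals is consistent.

1. Consistently, each of $e(X^2)$, $wL(X^2)$ and $L(X^2)$ has maximum exactly $2^{\mathfrak c}$ over regular Lindelöf $X$. Thus Theorem A(1) is optimal.
2. (U1) and (U2) are independent of ZFC. Both of Usuba's questions have negative answers.
3. Gorelic's conjecture is consistent.

These follow at once, since measurable and $\omega_1$-strongly compact cardinals exceed $2^{\mathfrak c}$. Theorem B is also optimal in the number of factors: by Theorem A(2), some fourth power has extent at least $2^{2^{\mathfrak c}}$.

The use of closed diagonals in spaces of ultrafilters follows [U1]. Labelling the levels of a tree by reals occurs in [U2]. Section 2 adds a twist by the direction of the first difference, in the spirit of the Erdős–Hajnal stepping-up lemma. Lemma 4.2 is the standard analysis of a measure after a Lévy collapse, due to Laver and to Galvin, Jech and Magidor [GJM].

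## 2. Proof of Theorem A

For a discrete set $D$, let $\beta D$ be its space of ultrafilters and let $D^*=\beta D\setminus D$. We use the same letter for a map and for its continuous extension to ultrafilters.

We need one classical fact:

> In a compact space $K$, the complement of a countable union of zero sets is Lindelöf.

Indeed, if the zero sets are $f_n^{-1}(0)$, then $x\mapsto(x,(1/f_n(x))_n)$ embeds the complement as a closed subspace of $K\times\mathbb R^\omega$.

A **good colouring of $D$** is a function $\chi$ on $D^*$ with the following property. For each colour $k$, every compact subset of $\chi^{-1}(k)$ is covered by countably many zero sets of $\beta D$ that are contained in $\chi^{-1}(k)$.

**Lemma 2.1.** If $D$ has a good colouring with a countable set $I$ of colours, then there is a zero-dimensional Hausdorff Lindelöf space $X$ such that $X^I$ has a closed discrete subset of size $|D|$. If $I$ is finite, this subset is also open.

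*Proof.* Put $X_k=\beta D\setminus\chi^{-1}(k)$. Let $\mathcal O$ be a family of open subsets of $\beta D$ covering $X_k$. The uncovered set is compact and has colour $k$, so it is covered by zero sets $Z_n\subseteq\chi^{-1}(k)$, $n<\omega$. Then
$$X_k\subseteq\beta D\setminus\bigcup_nZ_n\subseteq\bigcup\mathcal O,$$
and the middle space is Lindelöf. Hence $X_k$ is Lindelöf.

Since $\bigcap_kX_k=D$, the diagonal of $(\beta D)^I$ meets $\prod_kX_k$ in a closed copy of $D$. For finite $I$, its points are isolated. Take $X=\bigoplus_kX_k$. ∎

**Lemma 2.2 (stepping up).** Let $\chi_0,\chi_1$ be good colourings of an infinite cardinal $\mu$. Assume:

$(*)$ Whenever ordinals $\alpha_\sigma<\mu$, $\sigma\in2^{<\omega}$, increase strictly along branches, there are $b\in2^\omega$ and free ultrafilters $u_0,u_1$ on $\mu$ such that $\{\alpha_{b\restriction n}:b(n)=i\}\in u_i$ for $i<2$, and $\chi_0(u_0)\ne\chi_1(u_1)$.

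Then $D=\{0,1\}^\mu$ has a good colouring that uses only colours of $\chi_0$ and $\chi_1$.

*Proof.* For $z\in D$, let $\Delta_z:D\setminus\{z\}\to\mu$ send $w$ to the first coordinate where $w$ differs from $z$. Put
$$N_z=\{p\in D^*:\Delta_z(p)\text{ is free}\}.$$
Every $p\in D^*$ lies in some $N_z$. To see this, choose $z(\alpha)$ recursively so that the set of extensions of $(z\restriction\alpha)^\frown(1-z(\alpha))$ is not in $p$.

For $p\in N_z$, define
$$\chi(p)=\chi_i(\Delta_z(p)),\qquad\text{where }z^{-1}(i)\in\Delta_z(p).$$
This does not depend on $z$. Suppose $p\in N_z\cap N_{z'}$ and $\alpha=\Delta_z(z')$. Every extension $w$ of $z\restriction\alpha$ satisfies $\Delta_z(w)=\alpha$ or $\Delta_{z'}(w)=\alpha$, so the set of these extensions is not in $p$. Off this set, $\Delta_z=\Delta_{z'}<\alpha$. Finally, $z$ and $z'$ agree below $\alpha$.

Let $C\subseteq\chi^{-1}(k)$ be compact, and fix $z$. For $i<2$, the set
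$$E_{z,i}=\{u\in\Delta_z[C]\cap\mu^*:z^{-1}(i)\in u\}$$
is compact and has $\chi_i$-colour $k$. Cover it by countably many zero sets of $\beta\mu$ of $\chi_i$-colour $k$, chosen inside the clopen set $\{u:z^{-1}(i)\in u\}$. This has two consequences.

* Taking preimages, $C\cap N_z$ is covered by countably many zero sets of $\beta D$ of colour $k$.
* Removing these zero sets from the compact set $\Delta_z[C]$ leaves $S_z:=\Delta_z[C]\cap\mu$. So $S_z$ is Lindelöf and discrete, hence countable.

It therefore suffices to cover $C$ by countably many sets $N_z$.

For $t\in2^{<\mu}$, let $C_t=\{p\in C:\{w:t\subseteq w\}\in p\}$. Call $t$ *large* if $C_t$ is not covered by countably many $N_z$. Initial segments of large nodes are large.

Every large $t$ has an extension $s$ such that both $s^\frown0$ and $s^\frown1$ are large. Otherwise the large extensions of $t$ form a chain, and some $z\in D$ extends them all. Then
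$$C_t\subseteq N_z\cup\bigcup\{C_{(z\restriction\alpha)^\frown(1-z(\alpha))}:\alpha\in S_z,\ \alpha\ge\operatorname{dom}t\}.$$
This union is countable and none of the displayed nodes is large, a contradiction.

Suppose that the empty node is large. Choose $t_\sigma$, $\sigma\in2^{<\omega}$, so that each $t_\sigma{}^\frown i$ is large and is extended by $t_{\sigma^\frown i}$. Apply $(*)$ to $\alpha_\sigma=\operatorname{dom}t_\sigma$, obtaining $b,u_0,u_1$. Let $z$ extend all $t_{b\restriction n}$.

Then $z(\alpha_{b\restriction n})=b(n)$. Also $\alpha_{b\restriction n}\in\Delta_z[C]$, because the other successor of $t_{b\restriction n}$ is large. Since $\Delta_z[C]$ is closed, $u_i\in E_{z,i}$. Hence $\chi_0(u_0)=k=\chi_1(u_1)$, a contradiction. ∎

**Proof of A(1).** Fix an injection $r:\mathfrak c\to2^\omega$ and a Bernstein set $B\subseteq2^\omega$. Thus neither $B$ nor its complement contains an uncountable compact set. For a free ultrafilter $u$ on $\mathfrak c$, let $\chi(u)=1$ if $\lim_u r\in B$, and let $\chi(u)=0$ otherwise.

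This colouring is good. A compact monochromatic set has only countably many limits. For each $y$, the set $\{u\text{ free}:\lim_ur=y\}$ is a zero set, since it is a fibre of a continuous map to $2^\omega$ with at most one isolated point removed.

We verify $(*)$ for $\chi_0=\chi$ and $\chi_1=1-\chi$. Put $y_\sigma=r(\alpha_\sigma)$. We construct $y\in2^\omega$ and nodes $\sigma_n$ such that
$$\sigma_{n+1}\supseteq\sigma_n{}^\frown(n\bmod2),$$
and such that $\{\sigma:y_\sigma\restriction n=y\restriction n\}$ contains $\sigma_n$ and is dense above it.

Start with $\sigma_0=\emptyset$. At step $n$, split this dense set according to the value $y_\sigma(n)$. One of the two parts is dense above some extension of $\sigma_n{}^\frown(n\bmod 2)$. Let $y(n)$ be the corresponding value, and choose $\sigma_{n+1}$ in that part above that extension.

Let $b=\bigcup_n\sigma_n$, and let $u_i$ be a free ultrafilter containing $\{\alpha_{\sigma_n}:n\equiv i\pmod 2\}$. Both have limit $y$, so $\chi_0(u_0)\ne\chi_1(u_1)$. By Lemma 2.2, $2^{\mathfrak c}$ has a good colouring with two colours. Apply Lemma 2.1. ∎

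**Proof of A(2).** If $\chi$ is a good colouring of $\mu$, then the colourings $\chi_i(u)=(i,\chi(u))$ satisfy $(*)$: take any $b$ with infinitely many zeros and infinitely many ones. So we can pass from $\mu$ to $2^\mu$ by doubling the number of colours. Start with two colours on $\beth_2$. ∎

**Proof of A(3).** Consider the sets that have a good colouring with countably many colours. This class contains $\mathfrak c$ and is closed under subsets and power sets.

It is also closed under disjoint unions $D=\bigsqcup_{a\in A}D_a$ whose index set $A$ is in the class. Let $\pi:D\to A$ be the projection. Give $p$ the colour $(0,\chi_A(\pi p))$ if $\pi p$ is free, and the colour $(1,\chi_{D_a}(p))$ if $D_a\in p$. For colours of the first kind, pull back zero sets along $\pi$. A compact set with a colour of the second kind projects to a finite subset of $A$, so the goodness of the $\chi_{D_a}$ applies.

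Thus the least cardinal outside the class, if there is one, is strongly inaccessible. Apply Lemma 2.1 with $I=\omega$. ∎

## 3. Two topological lemmas

The rest of the paper proves Theorem B.

Let $X_c$, $c<3$, be Lindelöf spaces, and let $\varphi_c:D\to X_c$ be maps. We now call the indices $c<3$ *colours*.

A filter on $D$ **diverges** if no ultrafilter extending it has a convergent image under $(\varphi_0,\varphi_1,\varphi_2)$.

A function $h:D\to\omega$ is **$c$-bounded** if each point of $X_c$ has a neighbourhood $O$ such that $h$ is bounded on $\varphi_c^{-1}[O]$. Finite maxima of $c$-bounded functions are $c$-bounded.

**Lemma 3.1.** Let $\mathcal H$ be a proper, countably complete, divergent filter. There are $c$-bounded functions $h^c$, $c<3$, such that $\max(h^c,h^{c'})$ is unbounded on every member of $\mathcal H$ whenever $c\ne c'$.

*Proof.* Fix a pair of colours, and let $c''$ be the third. Since $X_{c''}$ is Lindelöf, the closures of the sets $\varphi_{c''}[A]$, $A\in\mathcal H$, have a common point. So some ultrafilter $p\supseteq\mathcal H$ has a convergent image in $X_{c''}$.

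For some $c$ in the pair, $\varphi_c(p)$ does not converge. Cover $X_c$ by open sets $O_n$, $n<\omega$, with $\varphi_c^{-1}[O_n]\notin p$. The function $d\mapsto\min\{n:\varphi_c(d)\in O_n\}$ is $c$-bounded and is unbounded on every member of $p$.

Do this for all three pairs. Let $h^c$ be the maximum of the functions obtained for colour $c$, or $0$ if there are none. ∎

For distinct $b,b'\in2^\omega$, let $\Delta(b,b')$ be their first difference.

**Lemma 3.2.** Fix $c$. There is no family $(h_b)_{b\in2^\omega}$ of $c$-bounded functions with the following property: for every countable $Z\subseteq2^\omega$ and every $b'\notin Z$, some $d\in D$ satisfies $h_b(d)\ge\Delta(b,b')$ for all $b\in Z$.

*Proof.* Given such a family, let $F_b$ be the closure in $X_c\times2^\omega$ of
$$\{(\varphi_c(d),b'):b'\ne b,\ h_b(d)\ge\Delta(b,b')\}.$$
Any countably many $F_b$ have a common point. Since $X_c\times2^\omega$ is Lindelöf, some point $(x,b)$ lies in all of them.

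Choose an open $O\ni x$ and $n$ such that $h_b<n$ on $\varphi_c^{-1}[O]$. Then $O\times\{b':b'\restriction n=b\restriction n\}$ is a neighbourhood of $(x,b)$ that misses $F_b$, a contradiction. ∎

## 4. The model

"$\lambda$-closed" refers to descending sequences of length less than $\lambda$. For a set $Y$, let $\operatorname{Fn}(Y)$ be the set of **countable** partial functions from $Y$ to $2$.

By Laver [La], a forcing of size $\lambda$ makes the supercompactness of $\lambda$ indestructible under $\lambda$-directed closed forcing. Since this forcing is small relative to $\kappa$, the cardinal $\kappa$ remains supercompact. Call the resulting model $V$.

Let $G$ be generic for the Lévy collapse $\mathbb P=\operatorname{Col}(\lambda,{<}\kappa)$, and put $W=V[G]$. In $W$, $\lambda$ is supercompact and $\kappa=\lambda^+$. Put
$$\mathfrak m=(2^{\aleph_0})^W<\lambda.$$

Let $H:\lambda\to2$ be generic over $W$ for $\mathbb A=\operatorname{Fn}(\lambda)$. This forcing is countably closed, weakly homogeneous and $\mathfrak m^+$-cc. In $W[H]$ we have CH, $2^{\aleph_1}=\lambda$ and $\kappa=\lambda^+$. This is our model.

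We repeatedly use that countable sequences of elements of $W$ belong to $W$. We also use the following consequence of genericity.

**(Gen)** If $(p_\xi)_{\xi<\omega_1}\in W$ is a sequence of conditions in $\mathbb A$ with pairwise disjoint domains, then some $p_\xi\subseteq H$.

Fix a cardinal $\theta\ge\kappa$. Let $D=(\mathcal P_\kappa\theta)^V$, and let $U\in V$ be a fine $\kappa$-complete ultrafilter on $D$.

**Proposition 4.1.** In $W[H]$, for any Lindelöf spaces $X_c$ and maps $\varphi_c:D\to X_c$, $c<3$, the filter generated by $U$ does not diverge.

This implies Theorem B. Suppose $\{O_\alpha:\alpha<\theta\}$ is an open cover of the product with no subcover of size $\le\lambda$. Each $d\in D$ has size at most $\lambda$ in $W[H]$, so we can choose $\varphi(d)\notin\bigcup_{\alpha\in d}O_\alpha$. By fineness, no ultrafilter extending $U$ contains any $\varphi^{-1}[O_\alpha]$. So the filter diverges, contrary to the proposition.

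In $W$, call $A\subseteq D$ **null** if it misses some member of $U$, and **positive** otherwise.

**Lemma 4.2.** In $W$, a union of fewer than $\kappa$ null sets is null. Moreover, there are an ordinal $\eta$ and positive sets $D_q$, indexed by $q\in\mathbb Q=\operatorname{Col}(\lambda,[\kappa,\eta))$, such that:

1. if $q'\le q$, then $D_{q'}\setminus D_q$ is null;
2. if $A\cap D_q$ is positive, then $D_{q'}\setminus A$ is null for some $q'\le q$.

*Proof.* Let $j_0:V\to N$ be the ultrapower by $U$. Put $\eta=j_0(\kappa)$ and $\delta=[\mathrm{id}]_U$. Then $j_0(\mathbb P)=\mathbb P\times\mathbb Q$. For $K\subseteq\mathbb Q$ generic over $W$, the embedding lifts to $j_0:W\to N[G\times K]$.

A set $A=\dot A^G$ is null if and only if $\mathbb Q$ forces $\delta\notin j_0(A)$. The forward direction is clear. For the converse, choose $p\in G$ with $(p,\emptyset)\Vdash\delta\notin j_0(\dot A)$. Since $j_0(p)=(p,\emptyset)$, Łoś's theorem gives $\{d:p\Vdash d\notin\dot A\}\in U$.

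Represent $q\in\mathbb Q\subseteq j_0(\mathbb P)$ as $[d\mapsto q_d]_U$, and let $D_q=\{d:q_d\in G\}$. Then $\delta\in j_0(D_q)$ if and only if $q\in K$. All the assertions follow from these two equivalences and from $\operatorname{crit}(j_0)=\kappa$. ∎

**Assume from now on that Proposition 4.1 fails.** By homogeneity, fix $\mathbb A$-names $\dot X_c,\dot\varphi_c$ that the trivial condition forces to be a counterexample. In $W$, let $\mathfrak U$ be the set of $\lambda$-complete ultrafilters on $D$ that extend $U$.

Section 5 attaches $c$-bounded functions to each $\mathcal U\in\mathfrak U$ and describes how they depend on $H$. Section 6 arranges ultrafilters and points along a tree. Section 7 uses $H$ to select a binary subtree that contradicts Lemma 3.2.

## 5. Templates

Work in $W$. A **template** consists of:

* a set $J$ of at most $\mathfrak m$ *symbols*, none of which is an ordinal;
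* a $\Delta$-system $(L_\nu)_{\nu<\omega_1}$ with root $C$, where $L_\nu\subseteq\lambda\cup J$ and $|L_\nu|\le\mathfrak m$; we put $L=L_0$ and $P=(L\cap\lambda)\setminus C$;
* bijections $g_\nu:L\to L_\nu$ that fix $C$ pointwise, send ordinals to ordinals, and send symbols to symbols;
* an injection $\pi:C\cap J\to P$;
* sets $T^c_n\subseteq\operatorname{Fn}(L)$, for $c<3$ and $n<\omega$, decreasing in $n$.

We require:

**(T)** For all $a\in\operatorname{Fn}(L\cap\lambda)$, $n<\omega$ and $c\ne c'$, some $r\in T^c_n\cup T^{c'}_n$ extends $a\cup(a\circ\pi)$.

Compositions of partial functions are taken wherever they are defined. For $e:J\to\lambda$, let $\hat e=e\cup\mathrm{id}_\lambda$.

**Lemma 5.1.** For each $\mathcal U\in\mathfrak U$ there are:

* a template $\tau_{\mathcal U}\in V_\lambda$;
* a set $\Omega_{\mathcal U}\in\mathcal U$ and injections $e_{\mathcal U}(d):J\to\lambda$ for $d\in\Omega_{\mathcal U}$;
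* names $\dot h^c_{\mathcal U,\nu}$ for $c$-bounded functions, for $c<3$ and $\nu<\omega_1$.

They satisfy:

1. For each $\beta<\lambda$ and $\mathcal U$-almost all $d$, all values of $e_{\mathcal U}(d)$ are at least $\beta$.
2. For $d\in\Omega_{\mathcal U}$, $\nu<\omega_1$ and $r\in T^c_n$, it is forced that
$$r\subseteq H\circ\widehat{e_{\mathcal U}(d)}\circ g_\nu\quad\Longrightarrow\quad\dot h^c_{\mathcal U,\nu}(d)\ge n.$$

*Proof.* Let $k$ be the ultrapower embedding by $\mathcal U$, and put $\Lambda=k(\lambda)$. Then $k(\mathbb A)=\operatorname{Fn}(\Lambda)$.

Represent each $x<\Lambda$ by a function $d\mapsto x[d]<\lambda$, taking the constant function when $x<\lambda$. If $x\ge\lambda$, then $x[d]$ exceeds any given $\beta<\lambda$ for almost all $d$. A condition $r\in\operatorname{Fn}(\Lambda)$ is represented by
$$r[d]=\{(x[d],r(x)):x\in\operatorname{dom}r\}.$$

Put $\vartheta=(2^{\mathfrak m})^+<\lambda$. We build a continuous increasing chain of sets $Y_\nu\subseteq\Lambda$, $\nu<\vartheta$, each of size at most $2^{\mathfrak m}$, starting with $Y_0=\emptyset$.

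Given $Y_\nu$, choose an injection $\pi_\nu:Y_\nu\setminus\lambda\to\lambda\setminus Y_\nu$. In the $\mathbb A$-extension, let $\mathcal H_\nu$ be the countably complete filter generated by $\mathcal U$ and the sets
$$B_x=\{d:H(x[d])=H(\pi_\nu(x))\},\qquad x\in Y_\nu\setminus\lambda.$$

This filter is proper. Let $p\in\mathbb A$, $A\in\mathcal U$ and a countable $\Gamma\subseteq Y_\nu\setminus\lambda$ be given. Extend $p$ so that its domain contains $\pi_\nu[\Gamma]$. Choose $d\in A$ such that the $x[d]$, $x\in\Gamma$, are distinct and lie outside that domain. A further extension forces $d\in\bigcap_{x\in\Gamma}B_x$.

The filter $\mathcal H_\nu$ extends $U$, so it diverges. Choose names $\dot h^c_\nu$ for the functions given by Lemma 3.1, and set
$$R^c_{\nu,n}=\{r\in\operatorname{Fn}(\Lambda):r[d]\Vdash\dot h^c_\nu(d)\ge n\text{ for almost all }d\}.$$

For each $d$, the value $(\dot h^c_\nu(d))_{c<3}$ is decided by a maximal antichain that involves at most $\mathfrak m$ coordinates. By Łoś's theorem, there is $\Sigma_\nu\subseteq\Lambda$ of size at most $\mathfrak m$ such that every $R^c_{\nu,n}$ is closed under restriction to $\Sigma_\nu$. Put
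$$Y_{\nu+1}=Y_\nu\cup\Sigma_\nu\cup\operatorname{ran}\pi_\nu.$$

*Claim.* For $a\in\mathbb A$, $n<\omega$ and $c\neq c'$, the condition $r=a\cup(a\circ\pi_\nu)$ has an extension in $R^c_{\nu,n}\cup R^{c'}_{\nu,n}$.

Suppose not. By Łoś's theorem, there is $A\in\mathcal U$ such that, for each $d\in A$, the condition $r[d]$ forces $\max(\dot h^c_\nu(d),\dot h^{c'}_\nu(d))<n$. Now $a$ forces that $r[d]\subseteq H$ for every $d$ in
$$A\cap\bigcap\{B_x:x\in\operatorname{dom}(a\circ\pi_\nu)\}.$$
This set belongs to $\mathcal H_\nu$, contradicting the choice of the names. The claim follows.

Apply Fodor's lemma on the ordinals of cofinality $\mathfrak m^+$. Since $(2^{\mathfrak m})^{\mathfrak m}=2^{\mathfrak m}$, there is a set $C$ with $\Sigma_\nu\cap Y_\nu=C$ for $\vartheta$ many $\nu$. For these $\nu$, put $L_\nu=\Sigma_\nu\cup\pi_\nu[C\setminus\lambda]$. The sets $L_\nu\setminus C\subseteq Y_{\nu+1}\setminus Y_\nu$ are pairwise disjoint.

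Since $|\operatorname{Fn}(L_\nu)|\le\mathfrak m$, the structures
$$\big(L_\nu;\ L_\nu\cap\lambda,\ (x)_{x\in C},\ \pi_\nu\restriction(C\setminus\lambda),\ (R^c_{\nu,n}\cap\operatorname{Fn}(L_\nu))_{c,n}\big)$$
have at most $2^{\mathfrak m}$ isomorphism types. Select $\omega_1$ isomorphic ones and reindex them by $\nu<\omega_1$. Let $g_\nu:L_0\to L_\nu$ be isomorphisms, and put
$$J=\bigcup_\nu L_\nu\setminus\lambda,\qquad \pi=\pi_0\restriction(C\setminus\lambda),\qquad T^c_n=R^c_{0,n}\cap\operatorname{Fn}(L_0).$$
The claim, followed by restriction to $L_0$, gives (T).

Let $\Omega_{\mathcal U}$ consist of those $d$ for which $x\mapsto x[d]$ is injective on $\bigcup_\nu L_\nu$, and $r[d]\Vdash\dot h^c_\nu(d)\ge n$ for all $\nu,c,n$ and all $r\in R^c_{\nu,n}\cap\operatorname{Fn}(L_\nu)$. These are at most $\mathfrak m$ requirements, so $\Omega_{\mathcal U}\in\mathcal U$. With $e_{\mathcal U}(d)(x)=x[d]$, both (1) and (2) hold. Finally, rename the members of $J$ as non-ordinals in $V_\lambda$. ∎

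Fix these objects for all $\mathcal U\in\mathfrak U$.

## 6. A tree of ultrafilters

We still work in $W$. Let $\mathbb T=(\omega_1\times2)^{<\omega}$. Its set of branches $(\omega_1\times2)^\omega$ has size $\mathfrak m$.

A **fork** is a pair $f=(\sigma,\xi)\in\mathbb T\times\omega_1$. Branches $t,t'$ **separate at $f$, with $t$ on side $i$,** if
$$\sigma^\frown(\xi,i)\subseteq t\qquad\text{and}\qquad\sigma^\frown(\xi,1-i)\subseteq t'.$$

**Lemma 6.1.** There are:

* templates $\tau^0,\tau^1$, with symbol sets $J^0,J^1$;
* subsets $I^i\subseteq J^i$ and a partial bijection $\sim$ between $I^0$ and $I^1$;
* injections $v^i_f:I^i\to\lambda$, for forks $f$ and $i<2$;
* ultrafilters $\mathcal U^i_t\in\mathfrak U$ with template $\tau^i$, for branches $t$ and $i<2$;
* points $d_{t,\zeta}\in D$, for branches $t$ and $\zeta<\omega_1$.

They satisfy:

**(a)** $v^0_f(x)=v^1_f(y)$ if and only if $x\sim y$.

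**(b)** The sets $\operatorname{ran}v^0_f\cup\operatorname{ran}v^1_f$ are pairwise disjoint. They lie above all ordinals in the $\Delta$-systems of $\tau^0$ and $\tau^1$.

**(c)** If $t,t'$ separate at $f$ with $t$ on side $i$, then for every $\zeta$ we have $d_{t',\zeta}\in\Omega_{\mathcal U^i_t}$ and
$$e_{\mathcal U^i_t}(d_{t',\zeta})=v^i_f\cup w_{t,t',\zeta},$$
where $w_{t,t',\zeta}$ has domain $J^i\setminus I^i$.

**(d)** The ranges of the maps $w_{t,t',\zeta}$ are pairwise disjoint.

*Proof.* In $V$, choose a cardinal $\Theta\ge\eta,|\mathbb Q|$ and an embedding $j:V\to M$ with critical point $\kappa$, $j(\kappa)>\Theta$ and ${}^\Theta M\subseteq M$. Then $j(\mathbb P)=\mathbb P\times\mathbb S$, where $\mathbb S=\operatorname{Col}(\lambda,[\kappa,j(\kappa)))$. Let $\rho:\mathbb S\to\mathbb Q$ be restriction. Both $\mathbb S$ and $\mathbb Q$ are $\lambda$-closed, in $W$ and in $M[G]$.

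For $K\subseteq\mathbb S$ generic over $W$, the embedding lifts to $j:W\to M[G][K]$. It fixes $\lambda$ and every element of $V_\lambda$, and the two models have the same $V_\lambda$. By elementarity, $\lambda$ is supercompact in $M[G][K]$.

By the closure of $M$, the sequence $(j(d\mapsto q_d))_{q\in\mathbb Q}$ belongs to $M$. So $(j(D_q))_{q\in\mathbb Q}$ has an $\mathbb S$-name in $M[G]$. In this proof, names are $\mathbb S$-names in $M[G]$. For subsets of $j(D)$, "null" and "positive" refer to $j(U)$.

Let $\dot A$ name a subset of $j(D)$, and let $(s,q)\in\mathbb S\times\mathbb Q$. We say that:

* $(s,q)$ **accepts** $\dot A$ if, for every $q'\le q$ in $\mathbb Q$, $s$ forces that $\dot A\cap j(D_{q'})$ is positive;
* $(s,q)$ **rejects** $\dot A$ if $s$ forces that $\dot A\cap j(D_q)$ is null.

These properties exclude each other and pass to stronger pairs. If a pair does not accept $\dot A$, some stronger pair rejects it. A pair that rejects each of fewer than $\lambda$ sets rejects their union. By $\lambda$-closure we obtain:

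**(S)** If $(s,q)$ accepts a union of fewer than $\lambda$ sets, some stronger pair accepts one of them.

Say that $(s_0,s_1)\in\mathbb S^2$ **links** $(\dot A^0,\dot A^1)$ if $(s_i,\rho(s_{1-i}))$ accepts $\dot A^i$ for both $i$. Any strengthening of $(s_i,\rho(s_{1-i}))$ is induced by a strengthening of $(s_0,s_1)$. We can therefore treat the two sides one after the other.

**Step 1.** *There are names $\dot{\mathcal U}^0,\dot{\mathcal U}^1$ for members of $j(\mathfrak U)$ with the following property. Whenever $s$ forces $\dot A^i\in\dot{\mathcal U}^i$ for both $i$, some pair $s_0,s_1\le s$ links $(\dot A^0,\dot A^1)$.*

Work in $M[G][K]$. Call a pair $(A^0,A^1)$ of subsets of $j(D)$ *unlinked* if there are names for these sets and a condition $s\in K$ such that no pair below $s$ links the names.

We claim that $j(D)^2$ is not covered by rectangles $A^0_\gamma\times A^1_\gamma$, $\gamma<\nu$, where $\nu<\lambda$ and all the pairs are unlinked. Suppose it is. By closure, a sequence of witnessing names belongs to $M[G]$, and a single $s\in K$ works for all of them.

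For $a\subseteq\nu$, let $\dot B^i_a$ name
$$\{d\in j(D):\{\gamma:d\in\dot A^i_\gamma\}=a\}.$$
For each $i$, these sets are forced to partition $j(D)$, because no new subsets of $\nu$ are added. Since $2^{|\nu|}<\lambda$, we may assume that $s$ decides which of them are empty.

The pair $(s,s)$ links $(j(D),j(D))$. Applying (S) twice gives a pair below $s$ that links some $(\dot B^0_a,\dot B^1_{a'})$. So $s$ must have decided that both sets are nonempty. The covering assumption now gives some $\gamma\in a\cap a'$. But then our pair links $(\dot A^0_\gamma,\dot A^1_\gamma)$, a contradiction.

By strong compactness of $\lambda$, there is a $\lambda$-complete ultrafilter on $j(D)^2$ containing no rectangle of an unlinked pair. Let $\mathcal U^0,\mathcal U^1$ be its projections. A pair with a null coordinate is unlinked, so both projections belong to $j(\mathfrak U)$. No pair in $\mathcal U^0\times\mathcal U^1$ is unlinked. Since $K$ was arbitrary, the maximal principle supplies the required names.

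**Step 2: stabilizing the coordinates.** Choose $s^*$ deciding the templates of $\dot{\mathcal U}^0,\dot{\mathcal U}^1$ to be $\tau^0,\tau^1$.

For $\mathcal U\in\mathfrak U$ with symbol set $J$, a partial injection $v$ from $J$ to $\lambda$, and $\beta<\lambda$, put
$$E_{\mathcal U}(v,\beta)=\{d\in\Omega_{\mathcal U}:v\subseteq e_{\mathcal U}(d),\ \ e_{\mathcal U}(d)(x)\ge\beta\text{ for }x\in J\setminus\operatorname{dom}v\}.$$
These sets decrease as $\beta$ increases. Let $\dot E^i(v,\beta)$ name the corresponding set for $\dot{\mathcal U}^i$. We prove:

**(†)** For every $s\le s^*$ and $\beta_0<\lambda$, there are $s_0,s_1\le s$ and partial injections $v^i$ from $J^i$ to $\lambda\setminus\beta_0$ such that $(s_0,s_1)$ links $(\dot E^0(v^0,\beta),\dot E^1(v^1,\beta))$ for every $\beta<\lambda$.

By Step 1 and Lemma 5.1(1), some pair below $s$ links the sets $\dot E^i(\emptyset,\beta_0)$. We treat each side in turn. So suppose that a pair in $\mathbb S\times\mathbb Q$ accepts $\dot A=\dot E^i(\emptyset,\beta_0)$. Let $\dot A_{\gamma,\beta}$ name the set of $d\in\dot A$ whose associated injection takes no value in $[\gamma,\beta)$.

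First, there are $\gamma<\lambda$ and a stronger pair that accepts $\dot A_{\gamma,\beta}$ for all $\beta$ with $\gamma<\beta<\lambda$. Otherwise, a descending construction of length $\mathfrak m^+$ gives a stronger pair rejecting these sets for $\mathfrak m^+$ pairwise disjoint intervals $[\gamma,\beta)$. Since $|J^i|\le\mathfrak m$, the rejected sets cover $\dot A$, which is impossible.

Fix such a $\gamma$ and such a pair. The set $\dot A_{\gamma,\beta}$ is covered by the sets $\dot E^i(v,\beta)$, where $v$ ranges over the fewer than $\lambda$ partial injections from $J^i$ to $[\beta_0,\gamma)$.

Suppose that for no such $v$ does a stronger pair accept $\dot E^i(v,\beta)$ for all $\beta$. Running through the $v$, we find one stronger pair and ordinals $\beta_v$ such that the pair rejects every $\dot E^i(v,\beta_v)$. For $\beta$ above $\gamma$ and all $\beta_v$, it rejects $\dot A_{\gamma,\beta}$, a contradiction. This proves (†).

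The *pattern* of $(v^0,v^1)$ consists of the two domains and the relation $v^0(x)=v^1(y)$. There are fewer than $\lambda$ patterns. Hence there are $s^{**}\le s^*$ and one pattern $(I^0,I^1,\sim)$ that can be used in (†) for all $s\le s^{**}$ and all $\beta_0$. Otherwise we could exclude the patterns one at a time, by strengthening $s$ and increasing $\beta_0$, and finally contradict (†).

**Step 3: building the tree.** Put $s_\emptyset=s^{**}$ and treat the forks one at a time, level by level. At $f=(\sigma,\xi)$, apply (†) below $s_\sigma$ with the fixed pattern. Take $\beta_0$ above all ordinals in the two $\Delta$-systems and all previously chosen values. This gives $s_{\sigma^\frown(\xi,i)}$ and $v^i_f$ for $i<2$, and it ensures (a) and (b).

For a branch $t$, let $s_t=\bigcup_ns_{t\restriction n}$. We maintain conditions $q_{t,\zeta}\in\mathbb Q$, initially equal to $\rho(s_t)$. They are strengthened during a recursion through the $\mathfrak m$ pairs $(t,i)$, with lower bounds taken at limits.

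At stage $(t,i)$, consider all $(t',\zeta)$ such that $t,t'$ separate at some fork $f$ with $t$ on side $i$. By linking, $s_t$ forces that all the sets
$$\dot E^i(v^i_f,\beta)\cap j(D_{q_{t',\zeta}}),\qquad\beta<\lambda,$$
are positive. The family of parameters $(v^i_f,D_{q_{t',\zeta}})$ has size at most $\mathfrak m$, so $j$ maps it pointwise. Also $j$ fixes $\lambda$, $\tau^i$ and each $v^i_f$. Apply elementarity to a lift with $s_t\in K$. We obtain, in $W$, an ultrafilter $\mathcal U^i_t\in\mathfrak U$ with template $\tau^i$ such that all the sets
$$E_{\mathcal U^i_t}(v^i_f,\beta)\cap D_{q_{t',\zeta}},\qquad\beta<\lambda,$$
are positive.

Now handle these $(t',\zeta)$ one at a time. Choose $\beta$ above the ranges of all maps $w$ defined so far. There are at most $\lambda<\kappa$ maps from $J^i$ to $\lambda$. By Lemma 4.2, $e_{\mathcal U^i_t}$ is therefore constant on a positive subset $B$ of the displayed set. Its constant value defines $w_{t,t',\zeta}$. Strengthen $q_{t',\zeta}$ so that $D_{q_{t',\zeta}}\setminus B$ is null.

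At the end, each $(t',\zeta)$ has been assigned at most $\mathfrak m$ sets $B$. All of them contain the final $D_{q_{t',\zeta}}$ modulo null sets. Choose $d_{t',\zeta}$ in their intersection. Then (c) and (d) hold. ∎

## 7. Proof of Proposition 4.1

Work in $W[H]$ with the objects of Lemma 6.1. A superscript $i$ indicates a component of $\tau^i$. Every sequence to which we apply (Gen) below is defined from objects of $W$ and countably many choices of elements of $W$. It therefore belongs to $W$.

### Choosing a colour

Call $r\in\operatorname{Fn}(L^i)$ **correct** if it agrees with $H$ on $\operatorname{dom}r\cap C^i\cap\lambda$.

**(T′)** For $a\in\operatorname{Fn}(P^i)$, $n<\omega$ and $c\ne c'$, some correct $r\in T^{i,c}_n\cup T^{i,c'}_n$ extends $a\cup(a\circ\pi^i)$.

This follows by density. Given $p\in\mathbb A$, apply (T) to $a\cup(p\restriction(C^i\cap\lambda))$ to obtain $r$. Then $p\cup(r\restriction(C^i\cap\lambda))$ is a condition forcing that $r$ is correct.

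On side $i$, call a colour $c$ **dead at $a$** if, for some $n$, no correct member of $T^{i,c}_n$ extends $a\cup(a\circ\pi^i)$. Call it **alive at $a$** if it is not dead at any extension of $a$. Both properties pass to extensions.

Each $a$ has an extension at which every colour is dead or alive. By (T′), at most one colour is dead there. So each $a$ has an extension at which two colours are alive.

Call $(x,y)$ **matched** if $x\in C^0$, $y\in C^1$ and $x\sim y$. A pair $(a^0,a^1)\in\operatorname{Fn}(P^0)\times\operatorname{Fn}(P^1)$ is **coherent** if
$$a^0(\pi^0x)=a^1(\pi^1y)$$
for every matched $(x,y)$ for which both sides are defined. It is **saturated** if, in addition, either side is defined exactly when the other is.

Every coherent pair extends to a saturated pair. Extending just one coordinate of a saturated pair gives a coherent pair.

Start with the empty pair. Extend side $0$ until two colours are alive there, saturate, and then extend side $1$ until two colours are alive there. Since there are only three colours, we obtain a coherent pair $(a^0_\emptyset,a^1_\emptyset)$ and **one colour $c$ that is alive on both sides**. Fix this $c$.

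### Choosing a binary subtree

For $u\in2^{<\omega}$, we construct nodes $\sigma_u\in\mathbb T$ and coherent pairs $(a^0_u,a^1_u)$, both increasing with $u$. Begin with $\sigma_\emptyset=\emptyset$.

Let $|u|=n$, and extend $(a^0_u,a^1_u)$ to a saturated pair $(a^0,a^1)$. Choose a correct $r^0_u\in T^{0,c}_n$ extending $a^0\cup(a^0\circ\pi^0)$.

Extend $a^1$ to $\tilde a$ by setting $\tilde a(\pi^1y)=r^0_u(x)$ whenever $(x,y)$ is matched and $x\in\operatorname{dom}r^0_u$. Saturation makes this consistent with $a^1$. Choose a correct $r^1_u\in T^{1,c}_n$ extending $\tilde a\cup(\tilde a\circ\pi^1)$. Then $r^0_u(x)=r^1_u(y)$ for all matched $(x,y)$ at which both are defined.

For a fork $f=(\sigma_u,\xi)$, consider the assignments
$$v^i_f(x)\longmapsto r^i_u(x)\qquad(i<2,\ x\in C^i\cap I^i\cap\operatorname{dom}r^i_u).\tag{1}$$
By Lemma 6.1(a), they form a condition. By Lemma 6.1(b), different $\xi$ give disjoint domains. Use (Gen) to choose a fork $f_u=(\sigma_u,\xi)$ for which $H$ satisfies (1). For $i<2$, set
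$$\sigma_{u^\frown i}=\sigma_u{}^\frown(\xi,i),\qquad a^i_{u^\frown i}=r^i_u\restriction P^i,\qquad a^{1-i}_{u^\frown i}=a^{1-i}.$$
Each new pair extends just one coordinate of $(a^0,a^1)$, so it is coherent.

For $b\in2^\omega$, let $t_b=\bigcup_n\sigma_{b\restriction n}$.

### Choosing the functions

Fix $b\in2^\omega$ and $i<2$. For each $\nu<\omega_1$, consider the following assignments, taken over all $n$ with $b(n)=i$ and all $x\in\operatorname{dom}r^i_{b\restriction n}\setminus C^i$:
$$
\begin{aligned}
g^i_\nu(x)&\longmapsto r^i_{b\restriction n}(x)&&\text{if }x\in P^i,\\
v^i_{f_{b\restriction n}}(g^i_\nu(x))&\longmapsto r^i_{b\restriction n}(x)&&\text{if }g^i_\nu(x)\in I^i.
\end{aligned}\tag{2}
$$
The assignments of the first kind are compatible, because the functions $r^i_{b\restriction n}\restriction P^i=a^i_{b\restriction(n+1)}$ form a chain. By Lemma 6.1(b), those of the second kind conflict neither with each other nor with those of the first kind. So (2) is a condition.

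Different $\nu$ give disjoint domains, by Lemma 6.1(b) and the disjointness of the sets $L^i_\nu\setminus C^i$. By (Gen), choose $\nu(b,i)$ for which $H$ satisfies (2). Define the $c$-bounded function
$$h_b=\max_{i<2}\ h^c_{\mathcal U^i_{t_b},\,\nu(b,i)}.$$

### Choosing a point

Let $Z\subseteq2^\omega$ be countable and let $b'\notin Z$. For $b\in Z$, write
$$n_b=\Delta(b,b'),\qquad i_b=b(n_b),\qquad r_b=r^{i_b}_{b\restriction n_b},\qquad g_b=g^{i_b}_{\nu(b,i_b)}.$$
The branches $t_b,t_{b'}$ separate at $f_{b\restriction n_b}$, with $t_b$ on side $i_b$. For $\zeta<\omega_1$, consider the assignments
$$w_{t_b,t_{b'},\zeta}(g_b(x))\longmapsto r_b(x)\qquad(b\in Z,\ x\in\operatorname{dom}r_b,\ g_b(x)\in J^{i_b}\setminus I^{i_b}).\tag{3}$$
By Lemma 6.1(d), these are conditions with pairwise disjoint domains. Choose $\zeta$ for which $H$ satisfies (3), and put $d=d_{t_{b'},\zeta}$.

Fix $b\in Z$, and write $i=i_b$ and $e=e_{\mathcal U^i_{t_b}}(d)$. We claim that
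$$r_b\subseteq H\circ\hat e\circ g_b.$$
By Lemma 6.1(c), each $x\in\operatorname{dom}r_b$ falls under one of the following cases.

* If $x\in C^i\cap\lambda$, use the correctness of $r_b$.
* If $x\in C^i\cap I^i$, use (1).
* If $x\notin C^i$ and $g_b(x)\in\lambda\cup I^i$, use (2).
* If $g_b(x)\in J^i\setminus I^i$, use (3).

Since $r_b\in T^{i,c}_{n_b}$, Lemma 5.1(2) gives $h_b(d)\ge\Delta(b,b')$. This holds for every $b\in Z$, contradicting Lemma 3.2.

This proves Proposition 4.1, and with it Theorem B. ∎

I do not know whether Theorem B needs large cardinals, or whether some bound below the least measurable cardinal is consistent for four factors.
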